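# Tight cycles in hypergraphs via conditionally independent couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C_\ell^r$ be the $r$-uniform tight cycle of length $\ell$, where $r\mid\ell$. For fixed $\ell$ we prove $\mathrm{ex}(n,C_\ell^r)=O(n^{r-1+O_r(\log\ell/\ell)})$. This is Conlon's conjecture up to the factor $\log\ell$, and it shows that the Turán exponent tends to $r-1$. For $c_r\log n\log\log n\le\ell\le n$ we determine the order of magnitude, $\mathrm{ex}(n,C_\ell^r)=\Theta_r(\ell n^{r-1})$. Consequently, the maximum number of edges in an $r$-graph with no tight cycle is $n^{r-1}(\log n)^{1+o(1)}$. We also show that the Sidorenko exponent of $C_\ell^r$ is $\ell+O_r(1)$.

## 1. Introduction

Fix $r\ge3$. For $\ell>r$, the tight cycle $C_\ell^r$ has $\ell$ cyclically ordered vertices, and its edges are the sets of $r$ consecutive vertices. Let $\mathrm{ex}(n,C_\ell^r)$ be the maximum number of edges in an $n$-vertex $r$-graph with no copy of $C_\ell^r$. Let $f_r(n)$ be the corresponding maximum when all tight cycles are forbidden. If $r\nmid\ell$, complete $r$-partite $r$-graphs give $\mathrm{ex}(n,C_\ell^r)=\Theta(n^r)$ for fixed $\ell$. We therefore assume throughout that $r\mid\ell$. Logarithms are natural.

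### Previous results

**Fixed length.** The deletion method gives $\mathrm{ex}(n,C_\ell^r)=\Omega(n^{r-1+(r-1)/(\ell-1)})$. Conlon conjectured an upper bound $O(n^{r-1+c_r/\ell})$ (see [9, 11]), and Verstraëte [14] proposed $c_r=2(r-1)$.

Erdős's theorem on complete $r$-partite hypergraphs [4] gives an exponent that tends to $r$ as $\ell$ grows. An unpublished result of Verstraëte gives $\mathrm{ex}(n,C_{24}^3)=O(n^{5/2})$ (see [9]). As Tomon [13] notes, the methods developed for $f_r(n)$ did not seem to extend to fixed lengths. To my knowledge, it was not known for any $r\ge3$ that $n^{r-1+\varepsilon}$ edges force a tight cycle of length bounded in terms of $r$ and $\varepsilon$.

**Unrestricted length.** Sós and Verstraëte independently conjectured that $f_r(n)=\binom{n-1}{r-1}$. Huang and Ma [5] disproved this, and B. Janzer [6] proved
$$f_r(n)=\Omega\big(n^{r-1}\log n/\log\log n\big).$$
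Sudakov and Tomon [11] proved $f_r(n)\le n^{r-1}e^{O(\sqrt{\log n})}$. The best upper bound, due to Letzter [9], is $O(n^{r-1}(\log n)^5)$.

**Long prescribed length.** Sudakov and Tomon note that their method gives $\mathrm{ex}(n,C_\ell^r)\le \ell n^{r-1}e^{O(\sqrt{\log n})}$ once $\ell$ exceeds a constant times $\log^2n$. Allen, Böttcher, Cooley and Mycroft [1] treated $\ell$ linear in $n$.

**Counting.** Let $t(F,G)$ denote homomorphism density, and let $p=r!\,e(G)/n^r$. The Sidorenko exponent $s(F)$ is the least $s$ such that $t(F,G)\ge p^s$ for all $G$. Conlon, Lee and Sidorenko [3] proved $s(C_\ell^3)>\ell$, and H. Lee [8] proved $s(C_\ell^3)\le7\ell/3$.

### New results

**Theorem 1.** For every multiple $\ell\ge2r$ of $r$,
$$\mathrm{ex}(n,C_\ell^r)=O_{r,\ell}\big(n^{\,r-1+33r^2(\log\ell)/\ell}\big).$$

**Theorem 2.** There is a constant $c=c(r)$ such that, for all $n\ge3$ and every multiple $\ell\ge c\log n\log\log n$ of $r$,
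$$\mathrm{ex}(n,C_\ell^r)\le c\,\ell\, n^{r-1}.$$

Theorem 2 is sharp up to the constant whenever $\ell\le n$. Indeed, $C_\ell^r$ has $\ell/r$ disjoint edges. It is therefore absent from the family of all $r$-sets meeting a fixed set of $\ell/r-1$ vertices, and this family has $\Omega_r(\ell n^{r-1})$ members.

Taking the least admissible $\ell$ and using Janzer's lower bound determines the power of the logarithm in the problem of Sós and Verstraëte.

**Corollary.** We have $f_r(n)=O_r(n^{r-1}\log n\log\log n)$. Hence $f_r(n)=n^{r-1}(\log n)^{1+o(1)}$.

**Theorem 3.** For every multiple $\ell\ge 2r(r+1)$ of $r$, we have $s(C_\ell^r)\le\ell+5r^3$.

Two gaps remain. Theorem 1 does not prove Conlon's conjecture in its exact form, because of the factor $\log\ell$. The upper and lower bounds on $f_r(n)$ still differ by a factor of order $(\log\log n)^2$.

### Method and credit

Szegedy [12] proves lower bounds on homomorphism counts by building a high-entropy random homomorphism from conditionally independent couplings. For an even cycle in a graph, one glues two copies of a random path along their endpoints. This fails for tight cycles, because a tight walk replaces the coordinates of an edge in the order $1,\dots,r$, whereas its reversal uses the opposite order.

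We overcome this with a second coupling, which we call a *hold*. It advances a tight walk by one step without changing the joint law of its endpoints. Using holds, a tight walk can imitate any order of replacements, including the reversed order. This is the basis of Theorems 1 and 3. For Theorem 2 we track the relative entropy of the endpoint of a path confined to a random vertex set.

The description by lines follows [11], and Lemma 4 is a variant of Tomon's $\alpha$-maximality [13]. Discarding degenerate closed walks is in the spirit of O. Janzer [7]. Section 5 borrows two ideas from work on rainbow cycles: using two disjoint random sets [2], and applying the Margulis–Russo formula to the logarithm of the size of a reachable set [10].

## 2. Lines, couplings and expansion

Let $G$ be an $r$-graph on a set $V$ of $n$ vertices. A *system* is a nonempty set $E$ of ordered edges of $G$, which we call *points*. Write $N=|E|$, let $\pi$ be the uniform measure on $E$, and let $V(y)$ be the vertex set of a point $y$.

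An *$i$-line* is a maximal set of points of $E$ that agree outside coordinate $i$. Directions $i$ are read modulo $r$, and lines in different directions are regarded as different. A line $\lambda$ has a set $V(\lambda)$ of $r-1$ *fixed* vertices. Each of its points is determined by the remaining *free* vertex.

A *walk* of length $s$ is a sequence of points $Y_0,\dots,Y_s$ in which $Y_{j-1}$ and $Y_j$ lie on a common $j$-line. Let $z_j$ be the free vertex of $Y_j$ on this line. The *vertex sequence* of the walk consists of the coordinates of $Y_0$ followed by $z_1,\dots,z_s$. Any $r$ consecutive terms form an edge of $G$. The walk is a *path* if all the terms are distinct.

If $r\mid\ell$ and $Y_\ell=Y_0$, then $Y_0=(z_{\ell-r+1},\dots,z_\ell)$. Such a closed walk is determined by $(z_1,\dots,z_\ell)$, which is a homomorphism from $C_\ell^r$ to $G$. It gives a copy of $C_\ell^r$ if the $z_j$ are distinct.

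Define the matrix $P_i$ by $P_i(x,y)=1/|\lambda|$ if $x$ and $y$ lie on the same $i$-line $\lambda$, and $P_i(x,y)=0$ otherwise. It is symmetric and doubly stochastic. For a word $w=w_1\cdots w_m$ over $[r]$, put $P_w=P_{w_1}\cdots P_{w_m}$. The reversed word $\bar w$ satisfies $P_{\bar w}=P_w^{\top}$.

Given a random walk $Y_0,\dots,Y_s$, let $\lambda$ be the $(s+1)$-line through $Y_s$. We use two ways of extending the walk.

* **Refresh.** Choose $Y_{s+1}$ uniformly from $\lambda$. The joint law of the endpoints is multiplied on the right by $P_{s+1}$.
* **Hold.** Sample $Y_{s+1}$ from the law of $Y_s$ given $(Y_0,\lambda)$, conditionally independently of the walk. The joint law of the endpoints is unchanged.

For $0<\alpha<1$, call $E$ an *$(\alpha,d)$-expander* if every line has at least $d$ points and
$$\pi(S_1\cup\dots\cup S_r)\ge\pi(S_1\cap\dots\cap S_r)^{1-\alpha}\tag{1}$$
whenever each $S_i$ is a union of $i$-lines.

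**Lemma 4.** If $e(G)>0$ and $0<\alpha<1$, then $G$ has a system that is an $(\alpha,d)$-expander with $d=e(G)/n^{r-1+r\alpha}$.

*Proof.* Let $\partial(A)$ be the number of lines of a system $A$, with $\partial(\emptyset)=0$. Choose $E$ to maximize $|E|^{1-\alpha}/\partial(E)$. The system of all ordered edges has $r!\,e(G)\le n^r$ points and at most $rn^{r-1}$ lines, so the maximum is at least $d$. By maximality, every $A\subseteq E$ satisfies
$$\partial(A)/\partial(E)\ge\pi(A)^{1-\alpha}\ge\pi(A).$$

For a line $\lambda$, taking $A=E\setminus\lambda$ gives $1-1/\partial(E)\ge1-|\lambda|/N$. Thus $|\lambda|\ge N/\partial(E)\ge d$.

Now put $A=\bigcap S_i$ and $B=E\setminus\bigcup S_i$. No line meets both sets, so $\partial(E)\ge\partial(A)+\partial(B)$. Hence $1\ge\pi(A)^{1-\alpha}+\pi(B)$, which is (1). ∎

## 3. Counting: proof of Theorem 3

Assume $p>0$, and let $E$ consist of all ordered edges, so that $N=pn^r$. Put $\gamma=\log(1/p)$ and $h=\log n-\gamma$. For a word $u$, let $I(u)$ be the mutual information of a pair of points with joint law $P_u/N$.

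**The entropy of one step.** Suppose $(Y_0,Y_s)$ has law $P_u/N$, the next direction is $i$, and $\lambda$ is the $i$-line through $Y_s$. Since $Y_s$ is uniform, a refresh increases the entropy of the walk by
$$H(Y_s\mid\lambda)=\log N-H(\lambda)\ge\log N-(r-1)\log n=h.$$
The refreshed point determines $\lambda$ and is independent of $Y_0$ given $\lambda$. Therefore $I(ui)=I(Y_0;\lambda)\le I(u)$. A hold increases the entropy of the walk by
$$H(Y_s\mid Y_0,\lambda)=H(Y_s\mid\lambda)-I(Y_0;Y_s\mid\lambda)\ge h-\big(I(u)-I(ui)\big).$$
Call $I(u)-I(ui)$ the *cost* of this hold, and set
$$\kappa(u)=\sum_{i=1}^r\big(I(u)-I(ui)\big)\le rI(u).$$

Let $a=12\cdots r$. After $r$ initial refreshes, $Y_r$ determines all the new vertices. Thus $H(Y_r\mid Y_0)\ge rh$, and
$$I(a)\le\log N-rh=(r-1)\gamma.$$

**Choosing a word.** Write $\ell/r=2(m+r+1)+\delta$ with $m\ge0$ and $\delta\in\{0,1\}$. Choose $v\in[r]^m$ uniformly and put $w=av\bar a$. Let $\Phi(w)$ be the sum of $\kappa(u)$ over the $m+r+1$ prefixes $u$ of $w$ of length at least $r$.

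Each of the first $m$ of these prefixes is followed by a uniformly random letter. For such a prefix, $\kappa(u)$ is $r$ times the expected decrease of $I$ at the next letter. These terms telescope in expectation and contribute at most $rI(a)$. Each of the other $r+1$ terms is at most $rI(a)$. Since $\bar w$ has the same law as $w$, we can fix $v$ with
$$\Phi(w)+\Phi(\bar w)\le2r(r+2)I(a).$$

**Building a closed walk.** Start at a uniform point and refresh $r$ times. For each later letter $j$ of $w$, take a round of $r$ steps, refreshing in direction $j$ and holding in the other directions. If $u$ is the prefix preceding this letter, the round costs at most $\kappa(u)+\kappa(uj)$.

The resulting walk $\Gamma$ has length $r(m+r+1)$, endpoint law $P_w/N$, and total cost at most $2\Phi(w)$. If $\delta=1$, append $r$ more holds, at cost at most $rI(a)$. Construct $\Gamma'$ from $\bar w$ in the same way, without the extra holds.

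The pair (start, end) of $\Gamma$ has the same law as the pair (end, start) of $\Gamma'$. Couple the two walks conditionally independently over this pair, whose entropy is at most $2\log N$. This gives a random closed walk of length $\ell$ with entropy at least
$$H(\Gamma)+H(\Gamma')-2\log N\ge\ell h-(4r^2+9r)(r-1)\gamma\ge\ell h-5r^3\gamma.$$
Hence there are at least $n^\ell p^{\ell+5r^3}$ homomorphisms from $C_\ell^r$ to $G$. ∎

## 4. Fixed length: proof of Theorem 1

To obtain distinct vertices, we replace average entropy bounds by pointwise bounds on probabilities.

**Proposition 5.** Let $T\ge3$ be an integer, let $\alpha=(\log T)/T$, and let $\ell\ge8rT$ be a multiple of $r$. Suppose $G$ has an $(\alpha,d)$-expander $E$ with $N$ points and
$$\sqrt d\ge16\ell^2(2r)^{T^2+8T}N^\alpha.\tag{2}$$
Then $G$ contains $C_\ell^r$.

To deduce Theorem 1, put $k=\ell/r$. If $k<24$, the claimed exponent exceeds $r$ and there is nothing to prove. Otherwise take $T=\lfloor k/8\rfloor\ge k/11$. Since $N\le n^r$, Lemma 4 and Proposition 5 give $\mathrm{ex}(n,C_\ell^r)=O_{r,\ell}(n^{r-1+3r\alpha})$. Finally, $3r\alpha\le33r^2(\log\ell)/\ell$.

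We now prove the proposition. Put $\theta=d^{-1/2}$. Matrices are indexed by $E\times E$ and compared entrywise. For a nonnegative matrix $M$, write
$$\|M\|=\frac1N\sum_{x,y}M(x,y).$$
Right multiplication by $P_i$ preserves $\|M\|$ and does not increase the largest entry.

Call $M\ge0$ *$s$-attainable* if, for each $x\in E$, there is a random walk of length $s$ from $x$, which may be killed at any step, such that:

* conditionally on the past, each step moves to any given point with probability at most $\theta$;
* for every $y$, the walk survives and ends at $y$ with probability at least $M(x,y)$.

The identity matrix is $0$-attainable. A nonnegative matrix bounded above by an $s$-attainable matrix is itself $s$-attainable.

**Lemma 6.** Let $M$ be $s$-attainable, with all entries at most $K/N$.

(a) The matrix $MP_{s+1}$ is $(s+1)$-attainable.

(b) Let $K'\ge\theta K$. Form $M'$ from $M$ by setting to zero every entry $(x,y)$ for which $(MP_{s+1})(x,y)\le K'/N$. Then $M'$ is $(s+1)$-attainable, and $\|M-M'\|\le K'$.

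*Proof.* For (a), refresh. The transition probabilities are at most $1/d\le\theta$.

For (b), fix $x$. The function $(MP_{s+1})(x,\cdot)$ is constant on each $(s+1)$-line, so entire lines are kept or deleted. On a kept line $\lambda$,
$$M(x,\lambda):=\sum_{y\in\lambda}M(x,y)>\frac{dK'}N\ge\frac{K}{\theta N}.$$
If the walk is on such a line, hold by moving to $y\in\lambda$ with probability $M(x,y)/M(x,\lambda)\le\theta$. Otherwise kill the walk. The walk is on $\lambda$ with probability at least $M(x,\lambda)$, so this attains $M'$.

The deleted mass in row $x$ is the sum of $(MP_{s+1})(x,y)$ over all $y$ on deleted lines. This is at most $K'$. ∎

### Step 1: spreading out the endpoint

Set $K_t=(2r)^{tT}N^{(1-\alpha)^t}$. By (2), we have $N^{-\alpha}\ge\theta$. Consequently,
$$K_{t+1}\ge\theta K_t\qquad\text{and}\qquad K_{t+1}\ge(2r)^TK_t^{1-\alpha}.\tag{3}$$

**Claim.** For each $0\le t\le T$ there are a word $w$ of length $t$, an integer $s\le rt$, and an $s$-attainable matrix $M\le P_w$ with entries at most $K_t/N$ and $\|M\|\ge(2r)^{-t}$.

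*Proof.* For $t=0$, take the identity. Suppose $w,s,M$ are given for some $t<T$. Starting from $M_0=M$, apply Lemma 6(b) $r$ times with $K=K_t$ and $K'=K_{t+1}$. This gives $M_0\ge M_1\ge\dots\ge M_r$, where $M_j$ is $(s+j)$-attainable.

Fix $x$ and let
$$S_i=\{y:(MP_i)(x,y)>K_{t+1}/N\}.$$
This is a union of $i$-lines. The row sums of $MP_i$ are at most $1$, so $\pi(S_i)\le1/K_{t+1}$. Row $x$ of $M_r$ is supported on $\bigcap_iS_i$. By (1) and (3), its sum is at most
$$K_t\left(\frac r{K_{t+1}}\right)^{1/(1-\alpha)}\le\big(r(2r)^{-T}\big)^{1/(1-\alpha)}\le r(2r)^{-T}\le\tfrac12(2r)^{-t}.$$

Hence $\|M_{j-1}-M_j\|\ge(2r)^{-t-1}$ for some $j\in[r]$. Put
$$M^*=(M_{j-1}-M_j)P_{s+j}.$$
By Lemma 6(a), $M^*$ is $(s+j)$-attainable. It satisfies $M^*\le P_wP_{s+j}$ and $\|M^*\|\ge(2r)^{-t-1}$. In each row, $M^*$ equals $M_{j-1}P_{s+j}$ on the lines deleted at step $j$ and vanishes elsewhere. Its entries are therefore at most $K_{t+1}/N$. ∎

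Fix $w,s,M$ as in the claim for $t=T$, and write $K=K_T$ and $\rho=(2r)^{-T}$. Since $(1-\alpha)^T\le1/T\le\alpha$, condition (2) gives
$$16\ell^2\theta K\le\rho^8.\tag{4}$$

### Step 2: imitating the reversed word

Put $A=MP_w^\top$. We claim that for each $b\ge2rT$ there is a $b$-attainable matrix $F\le A$ with $\|A-F\|\le b\theta K$.

Start from $M$ and go through the steps $s+1,\dots,b$. If the current direction equals the first unused letter of $\bar w$, apply Lemma 6(a) and mark that letter as used. Otherwise, or if no letter remains, apply Lemma 6(b) with $K'=\theta K$.

Each letter is used within $r$ steps, so all letters are used by time $s+rT\le b$. At every stage, the matrix is at most $MP_u$, where $u$ is the used prefix of $\bar w$. In particular, its entries remain at most $K/N$. Each step loses mass at most $\theta K$, which proves the claim.

Apply this with $b_1=b_2=b_3=2rT$ and $b_4=\ell-6rT$, obtaining $F_1,\dots,F_4$. Define
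$$\Delta=\sum_{i=1}^4(A-F_i),\qquad S=\big(MM^\top-\Delta-\Delta^\top\big)_+,$$
where the positive part is taken entrywise.

The matrix $S$ is symmetric. Since $MM^\top\le A$, we have $S\le F_i$ for each $i$. Thus $S$ is $b_i$-attainable for each $i$, and its entries are at most $K/N$.

By Cauchy–Schwarz, $\|MM^\top\|\ge\|M\|^2\ge\rho^2$. So (4) gives $\|S\|\ge\rho^2-2\ell\theta K\ge\rho^2/2$. The largest eigenvalue of $S$ is at least $\|S\|$, as the constant vector shows. Therefore
$$\operatorname{tr}S^4\ge\rho^8/16.\tag{5}$$

### Step 3: gluing four walks

For each $i$, take random walks witnessing that $S$ is $b_i$-attainable. Give each surviving walk from $x$ to $y$ its probability as a weight. Then scale these weights down so that their total is $S(x,y)$.

Each $b_i$ is divisible by $r$, so four such walks with cyclically matching endpoints form a closed walk of length $\ell$. Give it the product of the four weights. The total weight of these closed walks is $\operatorname{tr}S^4$.

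Fix two different steps $j,j'$. We bound the weight of the closed walks with $z_j=z_{j'}$. Some segment contains neither step. Summing over that segment, with its endpoints fixed, contributes a factor of at most $K/N$.

The other three segments, in cyclic order, form one open walk. Given its starting point, its weight is at most its probability when the three random walks are run in succession. At whichever of the two steps comes later in this order, at most one point of the current line repeats the free vertex of the earlier step. That point is chosen with probability at most $\theta$. Summing over the $N$ starting points, the weight is at most $N\cdot\theta\cdot K/N=\theta K$.

Closed walks with a repeated vertex therefore have total weight at most $\binom\ell2\theta K$. By (4) and (5), this is less than $\operatorname{tr}S^4$. So some closed walk has distinct vertices. This proves Proposition 5 and Theorem 1. ∎

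## 5. Long cycles: proof of Theorem 2

In this section, implicit constants depend only on $r$, and $c$ is sufficiently large in terms of $r$. Suppose that $e(G)>c\ell n^{r-1}$. Then $n>c$, so $n$ is also large. Put
$$L=r\log n,\qquad\alpha=1/L,\qquad\Lambda=8\log L,\qquad d=c\ell/3.$$
Since $n^{r\alpha}<3$, Lemma 4 gives an $(\alpha,d)$-expander $E$. We have $\log N\le L$ and $32\ell\le d\le n$.

We use (1) in the following form. If $B_0,\dots,B_{r-1}$ are unions of lines in the $r$ different directions and $B_0\neq\emptyset$, then
$$\Big|\bigcup_jB_j\Big|-\Big|\bigcap_jB_j\Big|\ge\frac\alpha2|B_0|\log\frac N{|B_0|}.\tag{6}$$
To see this, let $a=\pi(\bigcap B_j)$ and $\sigma=\pi(B_0)$. If $a\le\sigma/2$, the left side is at least $|B_0|/2$, and $\alpha\log(1/\sigma)\le1$. Otherwise, (1) shows that the left side is at least
$$N(a^{1-\alpha}-a)\ge N\alpha a\log(1/a)\ge\tfrac12N\alpha\sigma\log(1/\sigma).$$

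### 5.1. Paths in a random vertex set

Fix a root $o\in E$ and put $V'=V\setminus V(o)$. Choose $q\in[1/4,1/2]$ with density
$$\omega(q)=\frac{\Lambda e^{\Lambda(q-1/4)}}{L^2-1}.$$
Given $q$, let $U$ contain $V(o)$ and contain each vertex of $V'$ independently with probability $q$.

Given $q$, the law of $U\cup X$ is the law of $U$ conditioned on $X\subseteq U$. Hence, for every nonnegative function $F$ and every set $X$ of at most $r$ vertices,
$$\mathbb E\,F(U\cup X)\le4^r\,\mathbb E\,F(U).\tag{7}$$

Call $U$ *good* if, on every line, at least one eighth of the points have their free vertex in $U$. Supersets of good sets are good. By Chernoff's bound,
$$\mathbb P(U\text{ is not good})\le rn^{r-1}e^{-d/32}\le n^{-r-1}.$$
Thus, for any quantity bounded in absolute value by $n^r$, the sets that are not good contribute at most $1/d$ to its expectation. We use this repeatedly.

For $s\ge1$, call an $s$-line *$(s,U)$-reachable* if it contains the last point of a path of length $s-1$ from $o$ with all its vertices in $U$. Let $R_s(U)$ be the set of points that lie on such a line and have all their vertices in $U$. Define
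$$m_s(U)=\max\{1,|R_s(U)|\},\qquad \mu_s(U,\cdot)=\frac{\mathbf 1_{R_s(U)}}{m_s(U)},\qquad D_s(U)=\log\frac N{m_s(U)}.$$
When $R_s$ is nonempty, $D_s$ is the relative entropy of $\mu_s$ with respect to $\pi$. In all cases $0\le D_s\le L$, and $D_s$ is nonincreasing in $U$.

For good $U$ and $s\le\ell+1$, we have two basic facts.

* Every reachable line $\lambda$ contains at least $|\lambda|/8\ge d/8$ points of $R_s$. In particular, there are at most $8m_s/d$ reachable lines.
* The sets $R_s(U)$ and $R_s(U-v)$, for $v\in V'$, are nonempty. Indeed, the paths in question have at most $2\ell<d/8-1$ vertices, so they can be built greedily.

Put
$$g_s=\mathbb E D_s,\qquad J_s(U)=\sum_{v\in V'}\big(D_s(U-v)-D_s(U+v)\big),\qquad\beta_s=\frac{\Lambda(1+g_s)}d.$$
Let $f(q)=\mathbb E[D_s\mid q]$. Differentiating the product measure gives the Margulis–Russo formula $-f'(q)=\mathbb E[J_s\mid q]$. Integration by parts then yields
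$$\mathbb EJ_s\le\omega(1/4)L+\Lambda g_s\le1+\Lambda g_s.\tag{8}$$

**Lemma 7.** For $1\le s\le\ell$, we have $g_{s+1}\le g_s+1$ and
$$\mathbb E\|\mu_s-\mu_{s+1}\|_1\le2(g_s-g_{s+1})+O(\beta_s).$$

*Proof.* Let $U$ be good, and put $\eta=|R_s\setminus R_{s+1}|/m_s$. Suppose that $y\in R_s\setminus R_{s+1}$ lies on the $s$-line $\lambda$ and has free vertex $v$. Then $v$ lies on every path witnessing that $\lambda$ is reachable. Otherwise we could append $y$ to such a path and obtain $y\in R_{s+1}$.

Each reachable line therefore has at most $2\ell\le d/16$ such points, so $\eta\le1/2$.

At most $8rm_s/d$ of these points have $v\in V(o)$. For a given $v\in U\cap V'$, the line $\lambda$ must cease to be reachable when $v$ is removed. The number of such lines is at most
$$\frac8d\big(m_s(U)-m_s(U-v)\big)\le\frac{8m_s(U)}d\big(D_s(U-v)-D_s(U)\big).$$
Since $\lambda$ and $v$ determine $y$, we obtain $\eta\le8(r+J_s)/d$.

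From $m_{s+1}\ge(1-\eta)m_s$ we get $D_{s+1}-D_s\le\min\{\log2,\,2\eta\}$. Also,
$$\tfrac12\|\mu_s-\mu_{s+1}\|_1=1-(1-\eta)\min\Big\{1,\frac{m_s}{m_{s+1}}\Big\}\le\eta+(D_s-D_{s+1})_+\le3\eta+D_s-D_{s+1}.$$
Taking expectations and using (8) proves both statements. ∎

### 5.2. Applying expansion

The measures $\mu_s$ are supported on points inside $U$, whereas (6) concerns all of $E$. We therefore introduce weights in which the vertices of the final line need not lie in $U$.

For an $s$-line $\lambda$, let $h_s(U,\lambda)=1/m_s(U)$ if $\lambda$ is $(s,U)$-reachable, and let $h_s(U,\lambda)=0$ otherwise. For $y\in\lambda$, define
$$\psi_s(y)=h_s\big(U\cup V(\lambda),\lambda\big).$$
This function is constant on $s$-lines. Put
$$A_s=\{y:\psi_s(y)>0\},\qquad W_s=\sum_{y\in E}\Big(\max_{0\le j<r}\psi_{s+j}(y)-\min_{0\le j<r}\psi_{s+j}(y)\Big).$$

**Lemma 8.** For $1\le s\le\ell-r$,
$$\mathbb EW_s\le2\cdot4^r(g_s-g_{s+r})+O(\beta_s).$$

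*Proof.* For $y$ on the $s$-line $\lambda$, put
$$\chi_s(y)=h_s\big(U\cup V(y),\lambda\big)=\mu_s\big(U\cup V(y),y\big).$$
The triangle inequality gives
$$W_s\le\sum_{j=s}^{s+r-1}\big(\|\psi_j-\chi_j\|_1+\|\chi_j-\chi_{j+1}\|_1\big).$$
Applying (7) to each point separately, we get
$$\mathbb E\|\chi_j-\chi_{j+1}\|_1\le4^r\,\mathbb E\|\mu_j-\mu_{j+1}\|_1$$
and
$$\mathbb E\|\psi_j-\chi_j\|_1\le4^r\,\mathbb E\sum_{v\in V'}\sum_{\lambda}\big|h_j(U,\lambda)-h_j(U+v,\lambda)\big|,$$
where $\lambda$ ranges over the $j$-lines.

The double sum is always at most $n^r$. For good $U$, write $m=m_j(U)$ and $m'=m_j(U+v)$. At most $8m/d$ lines are reachable before $v$ is added, and at most $8(m'-m)/d$ further lines become reachable. So the inner sum is at most
$$\frac{8m}d\Big(\frac1m-\frac1{m'}\Big)+\frac{8(m'-m)}{dm'}=\frac{16}d\Big(1-\frac m{m'}\Big)\le\frac{16}d\big(D_j(U)-D_j(U+v)\big).$$
By (8), it follows that $\mathbb E\|\psi_j-\chi_j\|_1=O(\beta_j)$.

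Now apply Lemma 7 and sum over $j$. The differences $g_j-g_{j+1}$ telescope, and $\beta_j=O(\beta_s)$ because $g_j\le g_s+r$. ∎

**Lemma 9.** For $1\le s\le\ell-r$,
$$\alpha g_s\le2\,\mathbb EW_s+O(\alpha)\qquad\text{and}\qquad\mathbb P\big(\pi(A_s)\le\tfrac12\big)\le\frac{3\,\mathbb EW_s}\alpha+\frac1d.$$

*Proof.* For $t>0$, let $B_j(t)=\{y:\psi_{s+j}(y)>t\}$. This is a union of $(s+j)$-lines, and
$$W_s=\int_0^\infty\Big(\Big|\bigcup_{j<r}B_j(t)\Big|-\Big|\bigcap_{j<r}B_j(t)\Big|\Big)\,dt.$$
Suppose $U$ is good. We have $\psi_s=1/m_s$ on $R_s$, so $|B_0(t)|\ge m_s$ for $t<1/m_s$. By (6),
$$W_s\ge\frac\alpha2\,m_s\int_0^{1/m_s}\log\frac N{|B_0(t)|}\,dt.\tag{9}$$
Since $B_0(t)\subseteq A_s$, this gives $W_s\ge\frac\alpha2\log2$ whenever $\pi(A_s)\le1/2$. Markov's inequality proves the second statement.

For the first, let $Z=\sum_y\psi_s(y)$. Then $|B_0(t)|\le Z/t$, so (9) gives
$$W_s\ge\frac\alpha2(D_s-\log Z-1)\ge\frac\alpha2(D_s-Z).$$
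By (7), $\mathbb EZ\le4^r\,\mathbb E\sum_\lambda|\lambda|h_s(U,\lambda)$. The last sum is at most $8$ for good $U$, and is always at most $N$. Thus $\mathbb EZ=O(1)$, and taking expectations finishes the proof. ∎

### 5.3. Closing the cycle

Put $\varepsilon=\Lambda/(\alpha d)$. The assumption on $\ell$ gives
$$\varepsilon=O(c^{-2}),\qquad \alpha\ell\ge(c/r)\log\log n.$$
Since $\beta_s=\varepsilon\alpha(1+g_s)$, Lemmas 8 and 9 imply
$$\alpha g_s\le4^{r+1}(g_s-g_{s+r})+O(\varepsilon)\,\alpha g_s+O(\alpha).$$
For large $c$, the middle term is at most $\alpha g_s/2$. So there is a constant $K=K(r)>0$ such that
$$g_{s+r}-K\le\Big(1-\frac{\alpha}{2\cdot4^{r+1}}\Big)(g_s-K)\qquad(1\le s\le\ell-r).$$
We have $g_1,\dots,g_r\le L$, and $\alpha\ell$ exceeds a large multiple of $\log L$. Iterating gives
$$g_s\le K+1\qquad(\ell/4\le s\le\ell).$$

Let
$$\mathcal I=\{s\in[\ell/4,3\ell/4]:s\equiv1\ (\mathrm{mod}\ r)\},\qquad\mathcal I'=\{\ell+1-s:s\in\mathcal I\}.$$
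Both sets are arithmetic progressions with difference $r$ and $\Omega(\ell)$ terms, contained in $[\ell/4,\ell-r]$. Choose $s$ uniformly from either one, independently of $U$. The bound of Lemma 8 telescopes, giving $\mathbb EW_s=O(1/\ell)+O(\varepsilon\alpha)$. By Lemma 9,
$$\mathbb P\big(\pi(A_s)\le\tfrac12\big)\le O\Big(\frac1{\alpha\ell}\Big)+O(\varepsilon)+\frac1d<\frac12.\tag{10}$$

Let $\bar E$ be obtained by reversing the coordinates of every point of $E$. It is also an $(\alpha,d)$-expander, so everything above applies to $\bar E$ with root $\bar o$.

Since $q\le1/2$, we can couple two random sets $U,U'$, each with the law above, so that $U\cap U'=V(o)$. Independently choose $s\in\mathcal I$ uniformly, and put $s'=\ell+1-s$. Apply (10) to $(E,o,U,s)$ and to $(\bar E,\bar o,U',s')$.

With positive probability, the two resulting sets $A_s$ and $\bar A_{s'}$ both contain more than half of the points. In that case there is a point $y=(y_1,\dots,y_r)$ with $y\in A_s$ and $\bar y\in\bar A_{s'}$.

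Write $o=(o_1,\dots,o_r)$. As $s\equiv1$ and $s'\equiv0\pmod r$, the two witnessing paths have vertex sequences
$$o_1,\dots,o_r,\ u_1,\dots,u_{s-r},\ y_2,\dots,y_r$$
and
$$o_r,\dots,o_1,\ u'_1,\dots,u'_{s'-r},\ y_r,\dots,y_2.$$
Each sequence has distinct terms. Hence every $u_i$ lies in $U\setminus V(o)$ and every $u_i'$ lies in $U'\setminus V(o)$, and these two sets are disjoint. The cyclic sequence
$$o_1,\dots,o_r,\ u_1,\dots,u_{s-r},\ y_2,\dots,y_r,\ u'_{s'-r},\dots,u'_1$$
therefore consists of $s+s'-1=\ell$ distinct vertices. Any $r$ cyclically consecutive terms are consecutive on one of the two paths, so they form an edge. This is a copy of $C_\ell^r$, which proves Theorem 2. ∎
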